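\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{The density of binary forms of odd degree\\ that primitively represent a square}
\author{Claude}
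\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that when all integral binary forms $F$ of odd degree $n=2g+1\geq5$ are ordered by height, the upper density of those for which $z^2=F(x,y)$ has an integer solution with $\gcd(x,y)=1$ is at most $80\cdot2^{-g}$. In every odd degree $n\geq 5$, a positive proportion of these equations violate the Hasse principle. We further prove that, for fixed $m$ and large $n$, most of them have no primitive solution over any number field of odd degree at most $m$. These results are the odd-degree analogues of theorems of Bhargava and of Bhargava--Gross--Wang on hyperelliptic curves. The proofs count orbits of orthogonal groups on the rational points of a Lagrangian Grassmannian.
\end{abstract}

\section{Introduction}

In~\cite{Bha}, Bhargava proved that most hyperelliptic curves over $\Q$ have no rational points: among integral binary forms $F$ of even degree $2g+2$, those for which $z^2=F(x,y)$ has a nonzero rational solution have upper density $o(2^{-g})$. Bhargava, Gross, and Wang~\cite{BGW} later showed that most such curves have no points of any fixed odd degree. When $F$ has \emph{odd} degree, rational solutions always exist, and the interesting solutions are those in which $x$ and $y$ are coprime integers. Darmon and Granville~\cite{DG} proved that there are only finitely many of these if $F$ is separable of degree at least $5$. Swaminathan~\cite{Swa} began their statistical study, in families where the leading coefficient of $F$ is held fixed; see Theorem~\ref{thm-prev}.

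This paper treats the family of \emph{all} binary forms of a given odd degree. We obtain the same rate of decay as in Bhargava's theorem, with an explicit constant, and we also treat solutions over number fields.

\subsection{Primitive solutions}

Throughout, $n=2g+1\geq5$, and $F(x,y)=f_0x^n+f_1x^{n-1}y+\cdots+f_ny^n$ is a binary form with discriminant $\Delta(F)$. The {\bf height} of $F$ is $\max_i|f_i|$. Densities are taken among the integral forms of height at most $H$, with $n$ fixed and $H\to\infty$.

A pair $(a,b)$ in a ring $R$ is {\bf primitive} if it generates the unit ideal. It is a {\bf primitive solution} for $F$ if, in addition, $F(a,b)$ is a square in $R$. When no ring is named, we mean $R=\Z$. We call $F$ {\bf locally soluble} if it has primitive solutions over $\R$ and over every $\Z_p$. Primitive solutions give the integral points of a stacky curve, namely $\PP^1$ with a point of order $2$ at each root of $F$; see~\cite{BP,Swa}. We will not need this language.

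\subsection{Main results}

The strongest earlier result is the following.

\begin{theorem}[{\cite[Theorem~1]{Swa}}]\label{thm-prev}
Fix a nonzero integer $f_0$ such that $|f_0|$ is not a square, and let $\kappa$ be its squarefree part. Order the forms of degree $2g+1$ with leading coefficient $f_0$ by the weighted height of~\cite{Swa}. Then those with a primitive solution have upper density at most
\[
\prod_{p\mid\kappa}\Bigl(\frac1{p^2}+\frac{p-1}{p^{g+1}}\Bigr)+E,
\]
where $E=o(2^{-g})$ if $f_0$ is odd, and $E=O(2^{-\varepsilon_1g^{\varepsilon_2}})$ for some $\varepsilon_1,\varepsilon_2>0$ if $f_0$ is even. If $f_0$ is odd and $g\geq5$, a positive proportion have no primitive solution.
\end{theorem}

For the full family, we prove:

\begin{theorem}\label{thm-main}
Let $F$ run through all integral binary forms of degree $n=2g+1\geq5$, ordered by height. Then:
\begin{itemize}
\item[{\rm(a)}] The forms with a primitive solution have upper density at most $80\cdot2^{-g}$, and this upper density is $o(2^{-g})$ as $g\to\infty$;
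\item[{\rm(b)}] More than $98\%$ of forms are locally soluble, so that a proportion $1-o(2^{-g})$ of the locally soluble forms violate the Hasse principle; and
\item[{\rm(c)}] For every odd $n\geq5$, a positive proportion of forms have content $1$, are locally soluble, and have no primitive solution.
\end{itemize}
\end{theorem}

For example, fewer than $1\%$ of forms have a primitive solution once $n\geq27$. Together with~\cite{Bha}, part (a) shows that most binary forms of any large degree take no square value at coprime integers. Part (c) covers every odd degree to which the finiteness theorem of Darmon and Granville applies.

Every integral form has a primitive solution over the ring of integers of a quadratic field. For fields of odd degree the situation is different:

\begin{theorem}\label{thm-odd}
Fix $m\geq1$. As $n\to\infty$ through odd integers, the upper density of integral binary $n$-ic forms having a primitive solution over the ring of integers of some number field of odd degree at most $m$ tends to $0$.
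\end{theorem}

We do not show that these densities vanish for any fixed $n$.

\subsection{Comparison to earlier work}

Swaminathan remarks in~\cite[\S1.3]{Swa} that, by generalizing the equidistribution argument developed for quartic forms in~\cite{BSS1}, one can average Theorem~\ref{thm-prev} over $f_0$ and obtain an analogue for the full family. A qualitative form of Theorem~\ref{thm-main}(a) was thus anticipated there, although we know of no written proof. The bounds to be averaged are not exponentially small in $g$ when $f_0$ is even, and the positive-proportion statement begins in degree $11$. Neither that remark nor Theorem~\ref{thm-prev} concerns number fields.

The plan of converting solutions into orbits and bounding these by a product of local masses is due to Bhargava~\cite{Bha}. The action of an orthogonal group on self-adjoint operators was studied by Bhargava and Gross~\cite{BG}. Swaminathan~\cite{Swa,Swa2} attached such operators to primitive solutions by way of square roots of the inverse different, and our lattice in Proposition~\ref{prop-unram}(a) is modelled on his. We phrase the count in terms of Selmer structures and their local masses, following Bhargava, Shankar, and Swaminathan~\cite{BSS2}. They prove that unramified classes are soluble in their setting, whereas we need an inclusion in the opposite direction. Our count of $2$-adic discs is in the spirit of Poonen and Stoll~\cite{PS}.

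\subsection{The idea of the proof}

Let $\theta$ be a root of $f(x)=F(x,1)$. A primitive solution $(a,b)$ makes $\Q(\theta)$ into a quadratic space $W$, with pairing $\Tr\bigl((a-b\theta)\lambda\mu/f'(\theta)\bigr)$, on which $\theta$ acts as a self-adjoint operator $T$. We do not clear the denominator of $T$. Instead, we regard the graph of $T$ as a rational Lagrangian subspace of $W\oplus W$, whose height is comparable to that of $F$.

\medskip\noindent\emph{Step 1}: The Lagrangian Grassmannian has about $H^{n+1}$ rational points of height at most $H$, which is also the number of binary forms. So the average number of $\SO(W)$-orbits per form should be a product of local masses. To prove the upper bound, we must control the cusps of $\SO(W)$. We do this one Bruhat cell at a time, as in the computation of the constant term of a Siegel Eisenstein series. Irreducibility of $F$ excludes exactly enough cells for the resulting integral to converge.

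\medskip\noindent\emph{Step 2}: Over $\R$, the stabilizer of $T$ has order at least $2^g$, and few orbits come from solutions. This makes the real mass $O(2^{-g})$. The mass at $2$ and the product of the masses at odd primes are bounded independently of $n$.

\section{Selmer structures for families of binary forms}\label{sec-selmer}

In this section, we define Selmer structures and state our counting result, Theorem~\ref{thm-count} (\S\ref{sec-def}). We then construct local test functions (\S\ref{sec-orbits}), prove an equidistribution statement (\S\ref{sec-equi}), and bound the cusp (\S\ref{sec-cusp}). These are combined in \S\ref{sec-proofcount}. The degree $n$ is fixed, and implied constants may depend on it.

\subsection{Defining Selmer structures}\label{sec-def}

A form $F$ over a field $k$ of characteristic zero is {\bf nondegenerate} if $f_0\Delta(F)\neq0$. In that case, put $f(x)=F(x,1)$ and $K=K_F=k[x]/(f)$, let $\theta$ be the image of $x$, and set
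\[
\cT(F)=\{\xi\in K^\times/K^{\times2}: f_0\Nm(\xi)\in k^{\times2}\}.
\]
For $\delta\in K^\times$, let $W_\delta$ be the space $K$ with the pairing
\[
\langle\lambda,\mu\rangle_\delta=\Tr_{K/k}\bigl(\delta\lambda\mu/f'(\theta)\bigr).
\]
Multiplication by $\theta$ is self-adjoint, and the pair $(W_\delta,\theta)$ depends up to isomorphism only on the class $\xi$ of $\delta$. By Euler's formulas, $\Tr(\theta^j/f'(\theta))$ is $0$ for $0\leq j<n-1$ and is $1/f_0$ for $j=n-1$. Hence $W_\delta$ has determinant $(-1)^g\Nm(\delta)f_0^{-n}$, which is $(-1)^g$ modulo squares when $\xi\in\cT(F)$.

Let $p$ be an odd prime and let $F$ be a nondegenerate form over $\Z_p$. We say that $\xi\in\cT(F)$ is {\bf unramified} if $W_\delta$ contains a self-dual $\Z_p$-lattice $M$ with
\begin{equation}\label{eq-unram}
[M:M\cap\theta^{-1}M]=|f_0|_p^{-1}.
\end{equation}

Let $F^0$ be a nondegenerate form over $\Q_v$. By the implicit function theorem, each nearby form $F$ has a root $\theta_F\in K_{F^0}$ that depends analytically on $F$ and generates $K_{F^0}$. This identifies $K_F$ with $K_{F^0}$, so it makes sense for a subset of $\cT(F)$ to be locally constant in $F$. Put $\Z_\infty=\R$.

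A {\bf Selmer structure} $\cS$ consists of a finite set $S$ of places containing $2$ and $\infty$ and, for each $v\in S$ and each nondegenerate $F$ over $\Z_v$, a subset $\cS_v(F)\subset\cT(F)$. We require that $\cS_v(F)$ be locally constant in $F$, and that $\cS_v(uF)=u\,\cS_v(F)$ for all $u\in\Z_v^\times$. For $p\notin S$, we let $\cS_p(F)$ be the set of unramified classes. The {\bf Selmer set} $\Sel_\cS(F)$ of a nondegenerate integral form consists of the classes in $\cT(F)$ whose localizations lie in $\cS_v(F)$ for every $v$.

Let $\omega_v(F)$ be the number of irreducible factors of $F$ over $\Q_v$. For $v\in S$, the {\bf local mass} is
\[
\cM_v(\cS)=\text{the average of }\ \frac{\#\cS_v(F)}{2^{\omega_v(F)-1}},
\]
taken over $F\in\Z_p^{n+1}$ if $v=p$ and over $F\in[-1,1]^{n+1}$ if $v=\infty$.

\begin{theorem}\label{thm-count}
For any Selmer structure $\cS$, the integral forms $F$ with $\Sel_\cS(F)\neq\varnothing$ have upper density at most $\frac83\prod_{v\in S}\cM_v(\cS)$.
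\end{theorem}

\subsection{Orbits and measures}\label{sec-orbits}

Fix a quadratic space $W$ over $\Q$, of dimension $n$ and determinant $(-1)^g$, that has a self-dual lattice at each $p\notin S$. Choose a basis whose Gram matrix $Q$ lies in $\GL_n(\Z_p)$ for all $p\notin S$. Let $G=\SO(W)$, let $V$ be the space of self-adjoint operators on $W$, and let $Y=\mathbb G_m\times V$. The group $G$ acts by $h\cdot(q,T)=(q,hTh^{-1})$, and it preserves the binary form
\[
\pi(q,T)=q\det(x-yT).
\]
We use the volume forms
\[
dT=(\det Q)^{-g-1}\bigwedge_{i\leq j}d(QT)_{ij},\qquad d\mu=q^n\,dq\,dT
\]
on $V$ and $Y$. We also use the invariant form $dh$ on $G$ that equals $(\det Q)^{-g}\bigwedge_{i<j}d(QX)_{ij}$ on the Lie algebra. These forms do not depend on the basis, and we use the same symbols for the associated local measures. For $p\notin S$, we have $\Vol(V(\Z_p))=1$ and $\Vol(G(\Z_p))=\prod_{j=1}^g(1-p^{-2j})$. The Tamagawa number $\Vol(G(\Q)\backslash G(\A))$ equals $2$; see~\cite{Weil}.

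Let $k$ be $\Q$ or $\Q_v$, let $\xi\in\cT(F)$, and suppose that $W_\delta\simeq W\otimes k$. An isometry carries $\theta$ to an operator $T$ with $\pi(f_0,T)=F$. As $n$ is odd, the orthogonal group is $\pm G$. So the $G(k)$-orbit of $(f_0,T)$ is well defined, and we call it the {\bf orbit of $(F,\xi)$}. The stabilizer is $\{u\in K:u^2=1,\ \Nm(u)=1\}$. It has order $2^{\omega_v(F)-1}$ when $k=\Q_v$, and it is trivial when $F$ is irreducible over $k$.

For a matrix $T$ over $\Q_p$, define its denominator by $\nu_p(T)=[\Z_p^n:\Z_p^n\cap T^{-1}\Z_p^n]$. For $T$ over $\Q$, put $\nu(T)=\prod_p\nu_p(T)$. For $p\notin S$, let
\[
Y_p=\{(q,T)\in Y(\Q_p):|q|_p\,\nu_p(T)=1\}.
\]
For odd $p$, self-dual $\Z_p$-lattices of the same rank and determinant are isometric. Therefore, if $\xi$ is unramified at $p\notin S$, then $W_\delta\simeq W\otimes\Q_p$ and the orbit of $(F,\xi)$ meets $Y_p$.

For $v\in S$, define $\cM_v(W)$ in the same way as $\cM_v(\cS)$, but counting only the classes with $W_\delta\simeq W\otimes\Q_v$. Let $\Omega_v$ be a compact set of nondegenerate forms. If $v=p$, we assume that it lies in $\Z_p^{n+1}$ and is stable under $\Z_p^\times$. If $v=\infty$, we assume that it lies in $[-1,1]^{n+1}\cap\{f_0>0\}$.

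\begin{lemma}\label{lem-test}
For $v\in S$ and $\varepsilon>0$, there is a continuous, compactly supported function $\phi_v\geq0$ on $Y(\Q_v)$ such that:
\begin{itemize}
\item[{\rm(a)}] $\int_{G(\Q_v)}\phi_v(h^{-1}y)\,dh\geq1$ whenever $y$ is in the orbit of $(F,\xi)$ with $F\in\Omega_v$ and $\xi\in\cS_v(F)$;
\item[{\rm(b)}] $\int\phi_v\,d\mu$ is at most $\cM_p(W)+\varepsilon$ if $v=p$, and at most $2^n\cM_\infty(W)+\varepsilon$ if $v=\infty$; and
\item[{\rm(c)}] $\phi_\infty$ is supported in $q>0$, while $\phi_p$ is locally constant and invariant under $q\mapsto uq$ for $u\in\Z_p^\times$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $F^0\in\Omega_v$ and $\xi\in\cS_v(F^0)$ with $W_\delta\simeq W\otimes\Q_v$, and put $\eta=\delta/f'(\theta)$. For $F$ in a small neighborhood $U$ of $F^0$, the element $\eta f'(\theta_F)$ represents $\xi$. It defines the pairing $\Tr(\eta\lambda\mu)$, which is independent of $F$. A fixed isometry thus carries $\theta_F$ to an analytic family of operators $T(F)$. Consider the map
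\[
\iota\colon G(\Q_v)\times U\to Y(\Q_v),\qquad (h,F)\mapsto h\cdot(f_0,T(F)).
\]
Its nonempty fibers have $2^{\omega-1}$ elements, where $\omega=\omega_v(F^0)$.

We claim that $\iota^*d\mu=\pm dh\,dF$. Let $c_1,\dots,c_n$ be the coefficients of the characteristic polynomial, so that $dF=\pm q^n\,dq\,dc_1\cdots dc_n$. We must show that the exact sequence
\[
0\to\operatorname{Lie}G\xrightarrow{X\mapsto[X,T]}V\xrightarrow{dc}\Q_v^n\to0
\]
is compatible with the volume forms up to sign. This may be checked over the algebraic closure, with $Q=1$ and $T=\operatorname{diag}(t_1,\dots,t_n)$. There the first map multiplies the $(i,j)$-entry by $t_j-t_i$, while $(t_i)\mapsto(c_i)$ has Jacobian $\pm\prod_{i<j}(t_j-t_i)$. The claim follows.

Take continuous, compactly supported functions $\psi\geq0$ on $G(\Q_v)$ and $\rho\geq0$ on $U$, locally constant if $v$ is finite, with $\int\psi\,dh=1$. The function
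\[
y\mapsto2^{1-\omega}\sum_{\iota(h,F)=y}\psi(h)\rho(F)
\]
has orbital integral $\rho(F)$ on the orbit of $(F,\xi)$, and total integral $2^{1-\omega}\int\rho\,dF$. Sum these functions over $\xi$, and over a partition of unity for $\Omega_v$ supported in a small neighborhood of $\Omega_v$. This gives (a) and (b); at infinity we use the symmetry $F\mapsto-F$.

Finally, replacing $(F,\xi)$ by $(uF,u\xi)$ changes $q$ to $uq$ and leaves $T$ unchanged. So averaging $\phi_p$ over $u\in\Z_p^\times$ preserves (a) and (b), and gives (c).
\end{proof}

\subsection{Equidistribution of rational operators}\label{sec-equi}

Let $\Sym_r$ denote the symmetric $r\times r$ matrices. We use the classical evaluation of the Siegel series of the zero matrix~\cite{Kit,Shi}:
\begin{equation}\label{eq-siegel}
\sum_{X\in\Sym_r(\Q_p/\Z_p)}\nu_p(X)^{-s}=\frac{1-p^{-s}}{1-p^{r-s}}\prod_{j=1}^{\lfloor r/2\rfloor}\frac{1-p^{2j-2s}}{1-p^{2r+1-2j-2s}}.
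\end{equation}
It shows that the number of $X$ with $\nu_p(X)=p^k$ is $\ll(k+1)^{O(1)}p^{rk}$, uniformly in $p$. The product of~\eqref{eq-siegel} over all $p$ is $\zeta(s-r)$ times a series that converges absolutely at $s=r+1$, so
\begin{equation}\label{eq-den}
\#\{X\in\Sym_r(\Q/\Z):\nu(X)\leq Z\}\ll Z^{r+1}.
\end{equation}
For $p\notin S$, the volume $\sigma_p=\mu(Y_p)$ is $1-p^{-1}$ times the value of~\eqref{eq-siegel} at $r=n$ and $s=n+1$. Hence $\sigma_p\leq\prod_{j=1}^g(1-p^{-2j-1})^{-1}$, and
\begin{equation}\label{eq-43}
\prod_{p\notin S}\frac{\sigma_p}{\Vol(G(\Z_p))}\leq\prod_{k\geq2}(1-2^{-k})\zeta(k)=1.325\ldots<\frac43.
\end{equation}

With $\phi_v$ as in Lemma~\ref{lem-test}, define a function on $Y(\A)$ by
\[
\Phi_H(q,T)=\phi_\infty(q/H,T)\prod_{p\in S}\phi_p(q,T)\prod_{p\notin S}1_{Y_p}(q,T).
\]
The next result is a case of the equidistribution of rational points on flag varieties~\cite{FMT,Pey}. We prove it directly, since the exact constant matters.

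\begin{proposition}\label{prop-equi}
For each $h\in G(\A)$, we have
\[
\lim_{H\to\infty}H^{-n-1}\sum_{y\in Y(\Q)}\Phi_H(h^{-1}y)=\prod_{v\in S}\int\phi_v\,d\mu\cdot\prod_{p\notin S}\sigma_p.
\]
\end{proposition}

\begin{proof}
Translate $\phi_v$ by $h_v$ for $v\in S$, and replace the basis of $W$ by one that spans $h_p\Z_p^n$ for each $p\notin S$. This reduces us to $h=1$.

Put $\nu^S=\prod_{p\notin S}\nu_p$. A point $(q,T)$ contributes only if $q=q_S\nu^S(T)$, where $q_S$ lies in a finite set of positive $S$-units. Fix $q_S$. Then $\phi_p(q,T)=\phi_p(q_S,T)$ for $p\in S$. Choose an $S$-unit $N$ such that these functions of $T$ are periodic under the completions of $\Gamma=N Q^{-1}\Sym_n(\Z)$. For a character $\chi$ of the torus $V(\R)/\Gamma$, let
\[
D(s,\chi)=\sum_{T\in V(\Q)/\Gamma}\chi(T)\,\nu^S(T)^{-s}\prod_{p\in S}\phi_p(q_S,T).
\]
Decomposing $V(\Q)/\Gamma$ into its $p$-primary parts gives an Euler product, whose factors at $p\in S$ are constants. For $p\notin S$ and $\operatorname{Re}s\geq n+\frac12$, the factor is
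\[
1+a_p(\chi)p^{-s}+O(p^{2n-2\operatorname{Re}s}),
\]
where $a_p(\chi)$ is the sum of $\chi$ over the classes with $\nu_p=p$.

These classes correspond to the $p^n-1$ symmetric matrices of rank one over $\F_p$. If $\chi\neq1$, then for all but finitely many $p$, the value of $\chi$ at the matrix $\lambda ww^t$ is $e^{2\pi i\lambda B(w)/p}$ for a nonzero quadratic form $B$ over $\F_p$. Consequently,
\[
a_p(\chi)=p\cdot\#\{w\in\PP^{n-1}(\F_p):B(w)=0\}-\#\PP^{n-1}(\F_p)=O(p^{n-1}).
\]
So $D(s,\chi)$ is holomorphic for $\operatorname{Re}s>n+\frac12$ when $\chi\neq1$, and $D(s,1)/\zeta(s-n)$ is holomorphic in the same region. By the product formula, the residue of $D(s,1)$ at $s=n+1$ is $\Vol(V(\R)/\Gamma)\cdot c(q_S)$, where
\[
c(q_S)=\prod_{p\in S}\Bigl((1-p^{-1})\int\phi_p(q_S,T)\,dT\Bigr)\prod_{p\notin S}\sigma_p.
\]

Apply Ikehara's theorem to the series with weights $1$, $1+\operatorname{Re}\chi$, and $1+\operatorname{Im}\chi$, and then apply Weyl's criterion. We find that the points with the given $q_S$ contribute
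\[
(H/q_S)^{n+1}c(q_S)\int\phi_\infty\,d\mu+o(H^{n+1}).
\]
Finally, we have $q_S^{-n-1}\prod_{p\in S}(1-p^{-1})=\prod_{p\in S}\int_{q_S\Z_p^\times}|q|_p^n\,dq$. Summing over $q_S$ gives the result.
\end{proof}

\subsection{Bounding the cusp}\label{sec-cusp}

Given a lattice in a Euclidean space, the {\bf height} of a rational subspace is the covolume of the lattice points that it contains. We first count Lagrangians in general position.

\begin{lemma}\label{lem-open}
Let $L$ be a Euclidean lattice of rank $r$, spanned by vectors of length at most $C$. Give $L\oplus L^*$ its standard symplectic form. Then the number of rational Lagrangians transverse to $L$ and of height at most $H$ is $O_C(H^{r+1})$. Each has height at least the covolume $D$ of $L^*$.
\end{lemma}

\begin{proof}
Such a Lagrangian is the graph of a rational symmetric map $X$ from $L^*\otimes\Q$ to $L\otimes\Q$. Its height is
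\[
D\,\nu(X)\det(1+X^2)^{1/2},
\]
where $\nu(X)$ is computed in lattice bases and the determinant in orthonormal ones. The integral symmetric maps form a lattice of covolume $D^{-r-1}$, with a fundamental domain of diameter $O_C(1)$. A bounded translation of $X$ changes $\det(1+X^2)$ by a bounded factor.

In eigenvalue coordinates $z_1,\dots,z_r$ on $\Sym_r(\R)$, the density is a constant times $\prod_{i<j}|z_i-z_j|\leq\prod_i(1+z_i^2)^{(r-1)/2}$. So $\int\det(1+X^2)^{-s/2}dX$ converges for $s>r$, and the region $\det(1+X^2)^{1/2}\leq R$ has volume $O(R^{r+1/2})$. The required number is therefore
\[
\ll D^{r+1}\sum_{\substack{X\in\Sym_r(\Q/\Z)\\ \nu(X)\leq H/D}}\Bigl(\frac{H}{D\nu(X)}\Bigr)^{r+1/2}\ll H^{r+1},
\]
by~\eqref{eq-den} and partial summation.
\end{proof}

Now let $e_1,\dots,e_n,e_1^*,\dots,e_n^*$ be the standard symplectic basis of $\Z^{2n}$, taken to be orthonormal. For a rational subspace $\Lambda$ and $A\in\GL_{2n}(\R)$, write $\|A\Lambda\|$ for the covolume of $A(\Lambda\cap\Z^{2n})$. Let $P_j$ be the span of $e_1,\dots,e_j$, and let $U$ be the unipotent radical of the Borel subgroup of $\operatorname{Sp}_{2n}$ that fixes this flag.

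For $J\subset\{1,\dots,n\}$, put $d_j=\#(J\cap[1,j])$. Let $C_J$ be the set of rational Lagrangians with $\dim(\Lambda\cap P_j)=d_j$ for all $j$. These Bruhat cells partition the rational Lagrangians. The cell $C_J$ is the $U(\Q)$-orbit of the subspace $\Lambda_J$ spanned by the $e_j$ with $j\in J$ and the $e_j^*$ with $j\notin J$. For $x\in\R^n$, let $A_x$ multiply $e_j$ by $\exp(x_j)$ and $e_j^*$ by $\exp(-x_j)$. Put $x_{n+1}=0$.

\begin{lemma}\label{lem-cell}
Suppose that $x_j-x_{j+1}\geq-C$ for $1\leq j\leq n$. Then
\[
\#\{\Lambda\in C_J:\|A_x^{-1}\Lambda\|\leq H\}\ll_C H^{n+1}\exp\Bigl(\sum_{j=1}^n d_j(n+1-j+d_j)(x_j-x_{j+1})\Bigr).
\]
\end{lemma}

\begin{proof}
For $J=\varnothing$, this is Lemma~\ref{lem-open}. Suppose that $J\neq\varnothing$, and put
\[
E(A)=\sum_{\Lambda\in C_J}\|A^{-1}\Lambda\|^{-n-1}.
\]
The number to be bounded is at most $H^{n+1}E(A_x)$.

We first show that $E(1)$ is finite. For $\Lambda\in C_J$, the subspace $\Lambda_0=\Lambda\cap P_n$ has dimension $d_n\geq1$. The quotient $\Lambda/\Lambda_0$ is a Lagrangian in $\Lambda_0^\perp/\Lambda_0$, transverse to $P_n/\Lambda_0$, and $\|\Lambda\|=\|\Lambda_0\|\cdot\|\Lambda/\Lambda_0\|$. The lattice in $\Lambda_0^\perp/\Lambda_0$ is $L\oplus L^*$, where $L$ is the image of $P_n\cap\Z^{2n}$. Here $L$ has rank at most $n-1$ and is spanned by vectors of length at most $1$. By Lemma~\ref{lem-open}, the sum of $\|\Lambda/\Lambda_0\|^{-n-1}$ for fixed $\Lambda_0$ is $O(1)$. By a theorem of Schmidt~\cite{Sch}, the space $\Q^n$ has $O(Z^n)$ subspaces of height at most $Z$. Hence $E(1)\ll\sum_{\Lambda_0}\|\Lambda_0\|^{-n-1}<\infty$.

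For $u$ in a compact subset of $U(\R)$, the conjugate $A_x^{-1}uA_x$ is bounded. Therefore
\[
E(A_x)\asymp\overline E(x),\qquad\text{where}\quad\overline E(x)=\int_{U(\Z)\backslash U(\R)}E(uA_x)\,du.
\]
Let $U_J$ be the stabilizer of $\Lambda_J$ in $U$. Since $U(\Q)$ is transitive on $C_J$, unfolding shows that $\overline E(x)$ is a constant, independent of $x$, times
\[
\int_{U(\R)/U_J(\R)}\|A_x^{-1}u\Lambda_J\|^{-n-1}\,du.
\]

Put $\epsilon_j=1$ for $j\in J$ and $\epsilon_j=-1$ otherwise. The roots occurring in $U/U_J$ are $x_i-\epsilon_jx_j$, for $i\leq j$ with $i\notin J$. So the substitution $u\mapsto A_xuA_x^{-1}$ gives $\overline E(x)=\overline E(0)\exp(\Theta(x))$, where
\[
\Theta(x)=(n+1)\sum_j\epsilon_jx_j+\sum_{i\leq j,\ i\notin J}(x_i-\epsilon_jx_j).
\]
Evaluate this linear form at the vector whose first $k$ entries are $1$ and whose other entries are $0$. With $d=d_k$ and $d'=k-d$, the value is
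\[
(n+1)(d-d')+d'(d'+1)+d'(n-k)=d(n+1-k+d).
\]
Thus $\Theta(x)$ is the exponent in the statement.
\end{proof}

Let $Y(\Q)^{\rm irr}$ be the set of rational points $y$ for which $\pi(y)$ is irreducible.

\begin{proposition}\label{prop-cusp}
The function
\[
\Psi(h)=\sup_{H\geq1}H^{-n-1}\sum_{y\in Y(\Q)^{\rm irr}}\Phi_H(h^{-1}y)
\]
is integrable on $G(\Q)\backslash G(\A)$.
\end{proposition}

\begin{proof}
Write $W$ as the orthogonal sum of an anisotropic space $W_0$ and $\ell\leq g$ hyperbolic planes, with isotropic bases $w_k,w_k'$. Let $t\in G(\R)$ multiply $w_k$ by $t_k>0$ and $w_k'$ by $t_k^{-1}$, and act trivially on $W_0$. Put $\tau_k=t_k/t_{k+1}$, where $t_{\ell+1}=1$. The product of the positive roots, with multiplicity, is
\[
\prod_kt_k^{n-2k}=\prod_k\tau_k^{k(n-k-1)}.
\]
By reduction theory~\cite[Chapters 4--5]{PR}, there are $c>0$ and a compact set $\mathcal C\subset G(\A)$ such that
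\begin{equation}\label{eq-red}
\int\Psi\,dh\ll\int_{\tau_k\geq c}\ \sup_{\gamma\in\mathcal C}\Psi(t\gamma)\prod_{k=1}^\ell\tau_k^{-k(n-k-1)}\frac{d\tau_k}{\tau_k}.
\end{equation}

Give $W\oplus W$ the symplectic form $\langle u,v'\rangle-\langle v,u'\rangle$. The graph $\Lambda_T$ of a self-adjoint operator $T$ is Lagrangian. Choose a rational symplectic basis with $e_{2k-1}=(w_k,0)$ and $e_{2k}=(0,w_k)$ for $k\leq\ell$, completing it with the dual vectors $(0,w_k')$, $(-w_k',0)$ and a symplectic basis of $W_0\oplus W_0$. Then $t$ acts as $A_x$, where $x_{2k-1}=x_{2k}=\log t_k$ for $k\leq\ell$ and the other $x_j$ vanish. A fixed rational change of basis alters all heights by bounded factors.

Suppose that $\Phi_H((t\gamma)^{-1}y)\neq0$, with $y=(q,T)$ and $\gamma\in\mathcal C$. Then $q\ll H$, the operator $T'=t^{-1}Tt$ is bounded, and $q/\nu(T)$ lies in a fixed finite set of positive rational numbers. It follows that
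\[
\|A_x^{-1}\Lambda_T\|\asymp\nu(T)\det(1+T'^{\,t}T')^{1/2}\ll H.
\]

Let $E_k$ be the span of $w_1,\dots,w_k$, so that $\Lambda_T\cap P_{2k}\simeq E_k\cap T^{-1}E_k$. If $\pi(y)$ is irreducible, then $T$ does not preserve $E_k$. Hence $\Lambda_T$ lies in a cell with $d_{2k}\leq k-1$ for every $k\leq\ell$. For such a cell, $d_{2k}(n+1-2k+d_{2k})\leq(k-1)(n-k)$. As $\Phi_H$ is bounded, Lemma~\ref{lem-cell} gives
\[
\Psi(t\gamma)\ll\prod_{k=1}^\ell\tau_k^{(k-1)(n-k)}.
\]
Since $(k-1)(n-k)-k(n-k-1)=-(n-2k)\leq-1$, the integral~\eqref{eq-red} converges.
\end{proof}

\subsection{The proof of Theorem~\ref{thm-count}}\label{sec-proofcount}

Reducible forms have density zero, and $\Sel_\cS(-F)=-\Sel_\cS(F)$. We may therefore count irreducible forms with $f_0>0$ and double the result. The degenerate forms are a closed set of measure zero at each place. So, after discarding a set of arbitrarily small upper density, we may assume that $F/H\in\Omega_\infty$ and that $F\in\Omega_p$ for $p\in S$, for suitable compact sets $\Omega_v$.

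If $\delta$ represents a class in $\Sel_\cS(F)$, then $W_\delta$ is a space $W$ of the kind fixed in \S\ref{sec-orbits}. By the Hasse--Minkowski theorem, such spaces are determined by their localizations at $S$. They are thus finite in number, and
\begin{equation}\label{eq-sumW}
\sum_W\prod_{v\in S}\cM_v(W)\leq\prod_{v\in S}\cM_v(\cS).
\end{equation}

Fix $W$, and let $N_W(H)$ be the number of forms as above having a Selmer class $\xi$ with $W_\delta\simeq W$. For each of them, let $y$ be a rational point in the orbit of $(F,\xi)$. Its stabilizer in $G(\Q)$ is trivial. Its local orbit meets $Y_p$ for all $p\notin S$, and $y$ itself lies in $Y_p$ for all but finitely many $p$. By Lemma~\ref{lem-test}(a),
\[
\int_{G(\Q)\backslash G(\A)}\sum_{y'\in G(\Q)y}\Phi_H(h^{-1}y')\,dh=\int_{G(\A)}\Phi_H(h^{-1}y)\,dh\geq\prod_{p\notin S}\Vol(G(\Z_p)).
\]
Distinct forms give distinct orbits, so
\[
N_W(H)\prod_{p\notin S}\Vol(G(\Z_p))\leq\int_{G(\Q)\backslash G(\A)}\sum_{y\in Y(\Q)^{\rm irr}}\Phi_H(h^{-1}y)\,dh.
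\]

Divide by $H^{n+1}$. Proposition~\ref{prop-cusp} allows us to take the limit superior inside the integral, where Proposition~\ref{prop-equi} bounds it by a constant. The Tamagawa number is $2$. Using~\eqref{eq-43} and Lemma~\ref{lem-test}(b), and letting $\varepsilon\to0$, we obtain
\[
\limsup_{H\to\infty}\frac{N_W(H)}{H^{n+1}}\leq2\cdot\frac43\cdot2^n\prod_{v\in S}\cM_v(W).
\]
Now sum over $W$ using~\eqref{eq-sumW}, double, and divide by $2^{n+1}$. \qed

\section{A Selmer structure for primitive solutions}

In this section, we attach classes in $\cT(F)$ to local solutions and show that they are unramified at odd primes (\S\ref{sec-soluble}). We then estimate the number of such classes (\S\ref{sec-masses}). Theorems~\ref{thm-main} and~\ref{thm-odd} are deduced in \S\ref{sec-proofmain} and \S\ref{sec-proofodd}.

\subsection{Soluble classes}\label{sec-soluble}

Let $F$ be a nondegenerate form over $\Z_v$. Let $L/\Q_v$ be a finite extension with ring of integers $\cO_L$, where $\cO_L=L$ if $v=\infty$. Define $\Sol_L(F)$ to be the set of square classes in $(K\otimes L)^\times$ of the elements $a-b\theta$, as $(a,b)$ runs over primitive pairs in $\cO_L$ with $F(a,b)\in L^{\times2}$. Note that
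\begin{equation}\label{eq-norm}
f_0\Nm(a-b\theta)=F(a,b).
\end{equation}
For odd $m$, let $\Sol_v^{(m)}(F)$ be the set of products $\prod_i\Nm_{K\otimes L_i/K}(\xi_i)$, where $\xi_i\in\Sol_{L_i}(F)$ and $\sum_i[L_i:\Q_v]=m$. By~\eqref{eq-norm}, it is a subset of $\cT(F)$.

Suppose that an irreducible integral form $F$ has a primitive solution $(a,b)$ over the ring of integers of a number field of odd degree $m<n$. Then $F(a,b)\neq0$. The norm of $a-b\theta$ down to $K$ gives a class in $\cT(F)$ whose localizations lie in $\Sol_v^{(m)}(F)$ for all $v$.

\begin{lemma}\label{lem-const}
The set $\Sol_v^{(m)}(F)$ is locally constant in $F$, and $\Sol_v^{(m)}(uF)=u\Sol_v^{(m)}(F)$ for $u\in\Z_v^\times$.
\end{lemma}

\begin{proof}
The second claim holds because $(uF)(ua,ub)=u^{n+1}F(a,b)$ and $m$ is odd. For the first, there are only finitely many $L$ of degree at most $m$, so it suffices to treat $\Sol_L(F)$. The primitive pairs form a compact set, after we normalize their length if $v=\infty$. We may thus work near one pair $(a,b)$ and one form $F^0$.

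If $F^0(a,b)\neq0$, then the square classes of $F(a',b')$ and $a'-b'\theta_F$ are constant for $(a',b',F)$ near $(a,b,F^0)$. If $F^0(a,b)=0$, write $K\otimes L=L\times K'$, where $a-b\theta$ vanishes only in the first factor. The class of $a'-b'\theta_F$ in $K'$ is constant nearby. For a solution, its class in $L$ is then determined by~\eqref{eq-norm}. So nearby solutions give at most one class, independent of $F$. That class does occur: the root is simple, so $F^0$ takes a nonzero square value at a nearby pair, and so does every form sufficiently close to $F^0$.
\end{proof}

\begin{proposition}\label{prop-unram}
Let $p$ be odd, and let $F$ be a nondegenerate form over $\Z_p$. Every class in $\Sol_p^{(m)}(F)$ is unramified if {\rm(a)} $m=1$, or {\rm(b)} $p^2\nmid\Delta(F)$.
\end{proposition}

\begin{proof}
(a) Let $F(a,b)=c^2\neq0$. Suppose first that $(a,b)=(1,0)$, so that $\delta=1$ and $f_0=c^2$. Put $\beta_j=f_0\theta^j+f_1\theta^{j-1}+\cdots+f_j$. Then $\theta\beta_j=\beta_{j+1}-f_{j+1}$ and $\beta_n=0$. By Euler's formulas, $\beta_{n-1},\dots,\beta_0$ is the basis dual to $1,\theta,\dots,\theta^{n-1}$. In particular, $\langle\beta_i,\beta_j\rangle_1\in\Z_p$. Let $M$ be the lattice with basis
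\[
1,\ \theta,\ \dots,\ \theta^{g-1},\ c\theta^g,\ \beta_{g+1},\ \dots,\ \beta_{2g}.
\]
Its Gram matrix is integral, with ones on the antidiagonal and zeros above it. So $M$ is self-dual.

The following $n$ elements $\lambda\in M$ satisfy $\theta\lambda\in M$:
\[
1,\ \theta,\ \dots,\ \theta^{g-2},\ c\theta^{g-1},\ \beta_g,\ \beta_{g+1},\ \dots,\ \beta_{2g}.
\]
We claim that the pairs $(\lambda,\theta\lambda)$ are linearly independent in $(M/pM)^2$. Only the last pair involves the basis vector $\beta_{2g}$ in its first coordinate. The second coordinates of the others are, modulo $\Z_p\cdot1$, the last $2g$ basis vectors of $M$. This proves the claim, so the elements $\lambda$ form a basis of $M\cap\theta^{-1}M$. Since $\beta_g=c\cdot c\theta^g+\cdots$, its index in $M$ is $|c^2|_p^{-1}$, as required by~\eqref{eq-unram}.

In general, put $\delta=a-b\theta$, and choose $r,s\in\Z_p$ with $as-br=1$. The form $\widetilde F(x,y)=F(ax+ry,bx+sy)$ has leading coefficient $c^2$ and root $\widetilde\theta=(s\theta-r)/\delta$. The chain rule and the identity $\theta F_x(\theta,1)+F_y(\theta,1)=0$ give
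\[
\widetilde f'(\widetilde\theta)=\delta^{2-n}f'(\theta).
\]
Let $\widetilde M$ be the lattice constructed above for $\widetilde F$. It is self-dual for $\langle\,,\rangle_{\delta^{n-2}}$, so $M=\delta^{g-1}\widetilde M$ is self-dual for $\langle\,,\rangle_\delta$.

As $as-br=1$, the elements $\lambda$ and $\theta\lambda$ both lie in $M$ if and only if $\delta\lambda$ and $(s\theta-r)\lambda$ do. Thus
\[
M\cap\theta^{-1}M=\delta^{-1}(M\cap\widetilde\theta^{-1}M).
\]
This lattice has index $|c^2/\Nm(\delta)|_p^{-1}=|f_0|_p^{-1}$ in $M$.

(b) Here $F$ is nonzero modulo $p$, and its reduction has at most one multiple root. If there is one, it is a double root and corresponds to a ramified quadratic factor of $K$; let $\mathfrak p$ be the prime of that factor. If there is none, put $\mathfrak p=(1)$. In either case $\mathfrak p$ is the different of $K$.

Let $I$ be the fractional $\cO_K$-ideal $(1,\theta)$. By Gauss's lemma, its norm is $(f_0^{-1})$. For the roots $\theta_i$ of $f$, we then have
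\[
\frac{|f'(\theta_i)|}{\max(1,|\theta_i|)^{n-2}}=\prod_{j\neq i}\frac{|\theta_i-\theta_j|}{\max(1,|\theta_i|)\max(1,|\theta_j|)}.
\]
The right side is $1$ at roots that are simple modulo $p$, and is $p^{-1/2}$ at the others. Hence $f'(\theta)I^{2-n}=\mathfrak p$.

Let $(a,b)$ be a primitive solution over $\cO_L$ with $F(a,b)\neq0$. The ideal $(a-b\theta)I^{-1}$ of $K\otimes L$ is integral, has square norm $(F(a,b))$, and is supported on the roots congruent to $(a:b)$. If $(a:b)$ reduces to a simple root, the support is a single factor isomorphic to $L$, so the ideal is a square. Otherwise the ideal is trivial or supported above $\mathfrak p$.

So if $\delta$ is a product of norms as in the definition of $\Sol_p^{(m)}(F)$, then $\delta I^{-m}$ is a square times a power of $\mathfrak p$. Its norm is a square, and $\mathfrak p$ has norm $p$ if it is nontrivial. Hence $\delta I^{-m}$ is a square. As $m$ and $n$ are odd, there is a fractional ideal $M$ with $M^2=\delta^{-1}I^{n-2}$. Its dual in $W_\delta$ is $\delta^{-1}f'(\theta)\mathfrak p^{-1}M^{-1}=M$. Finally, $M\cap\theta^{-1}M=MI^{-1}$ has index $|f_0|_p^{-1}$ in $M$.
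\end{proof}

\subsection{The local masses}\label{sec-masses}

We begin with the real place.

\begin{lemma}\label{lem-real}
The average of $\#\Sol_\infty^{(m)}(F)/2^{\omega_\infty(F)-1}$ is $O_m(2^{-g})$, uniformly in $n$. For $m=1$, it is at most $\frac32\cdot2^{-g}$, and it is $o(2^{-g})$ as $g\to\infty$.
\end{lemma}

\begin{proof}
Suppose that $F$ has $r$ real roots, so that $r$ is odd and $\omega_\infty(F)-1=g+(r-1)/2$. The roots cut $\R^2$ into $2r$ sectors. The form $F$ is positive on $r$ of them, and the class of $a-b\theta$ is constant on each. Complex solutions have trivial class. So $\#\Sol_\infty^{(m)}(F)\leq mr^m$, which gives the first claim.

For $m=1$, the ratio is at most $2^{-g}\,r\,2^{-(r-1)/2}\leq\frac32\cdot2^{-g}$. By Dembo, Poonen, Shao, and Zeitouni~\cite[Theorem~1.2]{DPSZ}, the probability that a polynomial of degree $n$ with independent uniform coefficients in $[-1,1]$ has any fixed number of real roots tends to $0$. This gives the last claim.
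\end{proof}

Now let $L/\Q_p$ be finite, let $k\geq1$, and let $(a,b)$ be a primitive pair over $\cO_L$. Call a root $\theta_i$ {\bf $k$-close} to $(a,b)$ if $|a-b\theta_i|\leq p^{-k}\max(1,|\theta_i|)$. Call the pair {\bf $k$-crowded} if at least two roots are $k$-close to it. These conditions depend only on the image of the pair in $\PP^1(\cO_L/p^k)$, and they are compatible with the action of $\SL_2(\cO_L)$. If $(t,1)$ is $k$-crowded, then Gauss's lemma gives
\begin{equation}\label{eq-crowded}
|f(t)|\leq p^{-2k}\quad\text{and}\quad|f'(t)|\leq p^{-k}.
\end{equation}

\begin{lemma}\label{lem-cong}
Suppose that $(a,b)$ is not $k$-crowded. Let $(a',b')$ be a primitive pair with $F(a',b')\in L^{\times2}$ and $(a',b')\equiv u(a,b)\pmod{4p^k}$, where $u$ is a unit. Then the class of $a'-b'\theta$ is determined by $(a,b)$ and the square class of $u$. If no root is $k$-close to $(a,b)$, it is determined by $(a,b)$ alone.
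\end{lemma}

\begin{proof}
At a root that is not $k$-close, the ratio $(a'-b'\theta_i)/(u(a-b\theta_i))$ has the form $1+\eta$ with $|\eta|<|4|$. It is therefore a square in $L(\theta_i)$. A $k$-close root is unique, hence lies in $L$, and the class in the corresponding factor is determined by the others through~\eqref{eq-norm}. If there is no $k$-close root, then $u^nF(a,b)$ is a nonzero square, which determines the class of $u$.
\end{proof}

\begin{lemma}\label{lem-two}
The average of $\#\Sol_2^{(1)}(F)/2^{\omega_2(F)-1}$ is at most $20$.
\end{lemma}

\begin{proof}
Call the $3\cdot2^{k-1}$ fibers of $\PP^1(\Z_2)\to\PP^1(\Z/2^k)$ the discs of level $k$. Call such a disc crowded if its points are $k$-crowded. The measure on forms is $\SL_2(\Z_2)$-invariant, so~\eqref{eq-crowded} with $t=0$ shows that each disc of level $k$ is crowded with probability at most $2^{-3k}$. The total number $\kappa$ of crowded discs therefore has average at most $\sum_{k\geq1}3\cdot2^{k-1}2^{-3k}=\frac12$.

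For nondegenerate $F$, the number $\kappa$ is finite, and the maximal uncrowded discs partition $\PP^1(\Z_2)$ into $3+\kappa$ pieces. A piece of level $k$ is a union of four discs of level $k+2$. By Lemma~\ref{lem-cong}, it contributes at most $4$ classes if it has no $k$-close root. Otherwise it contains a root of $F$ in $\Q_2$, and it contributes at most $16$ classes.

If $F$ has $r$ roots in $\Q_2$, we obtain $\#\Sol_2^{(1)}(F)\leq4(3+\kappa)+12r$. Either $\omega_2(F)\geq r+1$ or $r=n\geq5$, and in both cases $r/2^{\omega_2(F)-1}\leq\frac12$. So the average is at most $14+6$.
\end{proof}

For solutions of higher degree, a softer bound suffices.

\begin{lemma}\label{lem-tight}
Fix a prime $p$, an odd $m$, and $\varepsilon>0$. There is a constant $B$ such that, for all large $n$, we have $\#\Sol_p^{(m)}(F)\leq B$ outside a subset of $\Z_p^{n+1}$ of measure at most $\varepsilon$.
\end{lemma}

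\begin{proof}
It suffices to prove this for $\Sol_L(F)$ with $L$ fixed. If no primitive pair over $\cO_L$ is $k$-crowded, then Lemma~\ref{lem-cong} gives $\#\Sol_L(F)\leq\#(\cO_L/4p^k)^2$. By the symmetry between $x$ and $y$, it is thus enough to show that~\eqref{eq-crowded} has a solution $t\in\cO_L$ with small probability, for large $k$ and uniformly in large $n$.

Let $\F$ be the residue field of $L$. Fix an integer $R\geq1$, and suppose that $n>pR$. For $e\in\Z_p[x]$ of degree less than $R$, adding $x\,e(x^p)$ to $f$ changes $f'$ modulo $p$ by $e(x)^p$. Given $\alpha\in\F$, at most one of the $p^R$ reductions of $e$ can make $f'$ modulo $p$ vanish to order at least $pR$ at $\alpha$. So outside an event of probability at most $p^{-R}\#\F$, the reduction of $f'$ vanishes to order less than $pR$ at every point of $\F$.

In that case, for $t\in\cO_L$, we have $|f'(t)|=\prod_\tau|t-\tau|$, where $\tau$ runs over the fewer than $pR$ roots of $f'$ having the same reduction as $t$. So~\eqref{eq-crowded} gives a root $\tau$ with $|t-\tau|\leq p^{-k/(pR)}$, and then $|f(\tau)|\leq p^{-k/(pR)}$. There are at most $pR\,\#\F$ possible roots $\tau$, and they do not depend on the constant term $f_n$. For each, the last inequality confines $f_n$ to a set of measure at most $p^{-k/(pR)}$. The total probability is thus at most
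\[
\#\F\cdot\bigl(p^{-R}+pR\,p^{-k/(pR)}\bigr).
\]
This is as small as we wish if we choose first $R$ and then $k$ large.
\end{proof}

\subsection{The proof of Theorem~\ref{thm-main}}\label{sec-proofmain}

(a) Take $S=\{2,\infty\}$ and $\cS_v=\Sol_v^{(1)}$ for $v\in S$. This is a Selmer structure by Lemma~\ref{lem-const}. By Proposition~\ref{prop-unram}(a), every irreducible form with a primitive solution has nonempty Selmer set. Theorem~\ref{thm-count}, with Lemmas~\ref{lem-real} and~\ref{lem-two}, bounds the upper density by
\[
\tfrac83\cdot20\cdot\tfrac32\cdot2^{-g}=80\cdot2^{-g},
\]
and also by $o(2^{-g})$.

\medskip
(b) Every nonzero form of odd degree has a primitive solution over $\R$. Call $F$ {\bf good} at $p$ if its reduction vanishes to order at most $1$ at some point of $\PP^1(\F_p)$. A good form has a primitive solution over $\Z_p$. Indeed, if $u=F(a,b)$ is a unit, then $F(ua,ub)=u^{n+1}$; and if the reduction has a simple root, Hensel's lemma applies.

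A form that is not good is divisible by $x^2y^2(x-y)^2$ modulo $p$. As $n\geq5$, this has probability $p^{-6}$. For $p\geq n$, a form that is not good vanishes modulo $p$, and there are $O((H/p)^{n+1})$ such nonzero forms of height at most $H$. Hence the forms that are good at every prime have lower density at least $1-\sum_pp^{-6}>0.98$. They are locally soluble and have content $1$.

\medskip
(c) For a prime $p>n$, let $\Sigma_p$ be the set of forms over $\Z_p$ such that
\[
F(px,y)\equiv up^n\prod_{i=1}^n(x-iy)\pmod{p^{n+1}}
\]
for some unit $u$. This set is nonempty, open, closed, and stable under $\Z_p^\times$. By Hensel's lemma, each of its members is $f_0\prod_i(x-p\rho_iy)$, with $f_0$ a unit and $\rho_i\equiv i\pmod p$. In particular, it is good at $p$, and $\omega_p(F)=n$.

Let $(a,b)$ be a primitive pair with $F(a,b)\in\Q_p^{\times2}$. If $a$ is a unit, then every component of $a-b\theta$ has the square class of $a$, which is that of $f_0$. This gives one class. If $a=pa'$, then $b$ is a unit and $F(a,b)=f_0p^n\prod_i(a'-\rho_ib)$. As $n$ is odd, we must have $a'\equiv\rho_ib\pmod p$ for some $i$. For $j\neq i$, the $j$th component of $a-b\theta$ has the square class of $pb(i-j)$, and the $i$th component is determined by~\eqref{eq-norm}. This gives at most $2n$ classes. Therefore
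\[
\frac{\#\Sol_p^{(1)}(F)}{2^{\omega_p(F)-1}}\leq\frac{2n+1}{2^{n-1}}\leq\frac{11}{16}\qquad\text{for }F\in\Sigma_p.
\]

Choose distinct primes $p_1,\dots,p_t>n$ and add them to the set $S$ of part (a). At these primes, let $\cS_p(F)$ be $\Sol_p^{(1)}(F)$ if $F\in\Sigma_p$, and empty otherwise. The integral forms lying in every $\Sigma_{p_i}$ make up a family of positive density $\prod_i\Vol(\Sigma_{p_i})$. By Theorem~\ref{thm-count}, the proportion of this family having a primitive solution is at most $80\cdot2^{-g}(11/16)^t$, which is less than $\frac12$ for large $t$. By the argument of (b) and the Chinese remainder theorem, more than $98\%$ of the family is good at every prime. This proves (c). \qed

\subsection{The proof of Theorem~\ref{thm-odd}}\label{sec-proofodd}

It suffices to treat fields of one odd degree $m$. We use two results of Bhargava, Shankar, and Wang~\cite[Theorems~1 and~5, and Appendix]{BSW}. First, for $n\geq5$ and odd $p$, the $p$-adic density of forms with $p^2\nmid\Delta(F)$ is
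\[
(1-p^{-1})^2(1+p^{-1})(1+p^{-1}-p^{-2})\geq1-3p^{-2}.
\]
Second, only $o(H^{n+1})$ forms of height at most $H$ have $p^2\mid\Delta(F)$ for some prime $p>H^{1/2}$. For each prime $p\leq H^{1/2}$, counting in residue classes modulo $p^2$ gives $O_n(H^{n+1}p^{-2})$ such forms. It follows that, for any integer $z\geq2$, the forms with $p^2\mid\Delta(F)$ for some $p>z$ have upper density at most $\sum_{p>z}3p^{-2}<3/z$, whatever the value of $n\geq5$.

Given $\varepsilon>0$, choose $z\geq2$ with $3/z<\varepsilon$, and let $S$ consist of $\infty$ and the primes $p\leq z$. By Lemma~\ref{lem-tight}, there is a constant $B$, independent of large $n$, such that the forms with $\#\Sol_p^{(m)}(F)>B$ for some $p\leq z$ have density at most $\varepsilon$. For $p\leq z$, let $\cS_p(F)$ be $\Sol_p^{(m)}(F)$ if this set has at most $B$ elements, and empty otherwise. Let $\cS_\infty=\Sol_\infty^{(m)}$. By Lemma~\ref{lem-const}, this is a Selmer structure.

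Let $n>m$ be large, and let $F$ be an irreducible form outside the two exceptional sets above. If $F$ has a primitive solution over the ring of integers of a field of degree $m$, then $\Sel_\cS(F)\neq\varnothing$ by Proposition~\ref{prop-unram}(b). By Theorem~\ref{thm-count} and Lemma~\ref{lem-real}, the forms having such a solution therefore have upper density at most
\[
2\varepsilon+O_m(B^z2^{-g}).
\]
Letting $n\to\infty$ and then $\varepsilon\to0$ completes the proof. \qed

\end{document}
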